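\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A homogeneously embedded wild 2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subset of $\R^3$ is homogeneously embedded if each of its points can be
carried to any other by a homeomorphism of $\R^3$ that preserves the subset.
Wild Cantor sets and wild simple closed curves with this property have long
been known. An old question, usually attributed to Bing, asks whether a
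homogeneously embedded $2$-sphere must be tame. We show that the answer is no.
We construct an embedding of the unit ball in $\R^3$ whose boundary is wild at
every point, and under which every rotation of the ball extends to a
homeomorphism of $\R^3$. The construction matches each stage of a defining
sequence with finitely many of its rotated copies. It uses Bing's sliding of
clasps, chains that can be unravelled from one end, and general position along
the Cayley graph of a free group of rotations.
\end{abstract}
\maketitle

\section{Background}

A $2$-sphere $\Sigma\subset\R^3$ is \emph{tame} if some homeomorphism of $\R^3$
takes it to a round sphere, and is \emph{wild} otherwise. A set $X\subset\R^3$
is \emph{homogeneously embedded} if for all $p,q\in X$ there is a homeomorphism
$H$ of $\R^3$ with $H(X)=X$ and $H(p)=q$.

The wild spheres of Alexander \cite{Al24} and of Fox and Artin \cite{FA48} have
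both tame points and wild points, so they are not homogeneously embedded. Bing's
hooked rug \cite{Bi61a} and Gillman's modification of it \cite{Gi64} are wild at
every point. Many conditions are known to force a sphere to be tame, the best
known being that its complement is uniformly locally simply connected
\cite{Bi61b}. Whether homogeneity is such a condition is a question from the same
period, usually attributed to Bing. See \cite{BC71,Bu75,Da78} for surveys of this
subject.

For sets of lower dimension, homogeneity does not imply tameness. Bothe
\cite{Bo67} and Shilepsky \cite{Sh74} constructed homogeneously embedded wild
simple closed curves, and Hinojosa and Verjovsky \cite{HV06} found further examples
among limit sets of Kleinian groups. These curves are intersections of solid tori,
and the homeomorphisms slide each stage along the one before it. For wild Cantor
sets with strong homogeneity properties see \cite{Da79,GRZ05}.

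For $2$-spheres, the closest earlier results concern variants of the question.
Burgess \cite{Bu77} proved that a sphere is tame from one side if it is locally
tame off a tame $0$-dimensional set over which it is homogeneous. Garza
\cite{Ga79} dealt with a question from \cite{Da78} in which every isotopy of the
sphere is required to extend to an ambient isotopy. To our knowledge the original
question has remained open. We answer it in the negative.

Matchings of defining sequences also appear in the work of Garity, Repov\v{s}, Wright and \v{Z}eljko
\cite{GRWZ11} on Bing-Whitehead Cantor sets. They show that an ambient
homeomorphism can be made to match two defining sequences stage by stage. In the
other direction, they discard finitely many Whitehead stages by unlinking, and
obtain a homeomorphism as a limit of matchings. Here we
build a defining sequence that can be matched with all of its
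rotations. Bing doubles supply the room to move a stage, through the sliding of
clasps introduced in \cite{Bi52}. Chains with a free end, of the kind used in
\cite{FA48,Gi64}, supply pieces that can be discarded. Two further ideas are
borrowed from elsewhere. The homeomorphisms are limits of conjugates, as in the
method of Anosov and Katok \cite{AK70}, and approximate invariance is obtained by
tapering a construction along an orbit, as in Berg's technique \cite{Be75}. The
proof does not depend on the theorems of the papers just mentioned.

Section \ref{ClaspSection} fixes notation, records the properties of clasps that we
use, and states the main result. Section \ref{ForestSection} contains three
results about arcs that follow a tree. In Section \ref{StageSection} we show how to
pass from one stage of the construction to the next. Section \ref{MainSection}
takes the limit, and Section \ref{QuestionSection} lists some questions.

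\section{Properties of Clasps}\label{ClaspSection}

\subsection{Tangles and Doubling}
Until the limit is taken in Section \ref{MainSection}, all arcs and
homeomorphisms are smooth. Let $B_t$ be the closed ball of radius $t$ about the
origin of $\R^3$, let $S_t=\partial B_t$, and let $E_t=\R^3-\Int B_t$. We omit the
subscript when $t=1$. An arc is \emph{descending} if it is transverse to the
spheres $S_t$. The distance between two rotations $f,g\in\SO$ is the angle of
$fg^{-1}$. This metric is invariant under left and right multiplication.

A \emph{tangle} in $E_t$ is a finite union of disjoint properly embedded arcs that
are transverse to $S_t$. We fix a simple closed curve $\mu$ in $\Int E$, to be
specified in Section \ref{MainSection}.

\begin{definition}
A tangle $C$ in $E_t$ \emph{holds} $\mu$ if $\mu\subset\Int E_t-C$ and some
homomorphism from $\pi_1(E_t-C)$ to the alternating group $\mathrm{Alt}(5)$ is
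nontrivial on $\mu$.
\end{definition}

Let $D$ be a disk. The \emph{clasp} in $D\times[0,1]$ is the pair of hooked arcs
from which Alexander's horned sphere is built. One arc has both ends in
$\Int D\times\{0\}$, the other has both ends in $\Int D\times\{1\}$, and they
otherwise lie in the interior. The fundamental group of their complement is free
of rank two, and $\partial D\times\{\frac12\}$ represents the commutator of a
pair of free generators \cite[Example 2B.2]{Ha02}.

A \emph{tube} about an arc $\alpha$ of a tangle in $E_t$ is a copy of
$D\times[0,1]$ in $E_t$ that has core $\alpha$, meets $S_t$ in its two end disks,
and misses $\mu$ and the other arcs. To \emph{double} $\alpha$ is to replace it by
the clasp in such a tube.

\subsection{Geometric Properties}

\begin{lemma}\label{ClaspLemma}
\begin{enumerate}
\item Suppose that $u<t$, that $\mu$ lies outside $B_t$, and that a tangle $C$ in
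$E_u$ meets $B_t$ in descending arcs joining $S_t$ to $S_u$. Then $C$ holds $\mu$
if and only if $C\cap E_t$ does.
\item If a tangle holds $\mu$, then it still does after one of its arcs is
doubled.
\item If $X$ is a compact subset of $\Int D\times[0,1)$ and $s>0$, then some
diffeomorphism of $D\times[0,1]$ that is the identity near the boundary takes $X$
into $D\times[0,s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The complement of $C$ in the shell between $S_u$ and $S_t$ is a product, so
inclusion induces an isomorphism of fundamental groups.

(2) Restrict the homomorphism to the exterior of the tube. Every element of
$\mathrm{Alt}(5)$ is a commutator. Hence the image of the meridian of the tube is
a commutator, and van Kampen's theorem extends the homomorphism over the
complement of the clasp.

(3) Reparametrize the second factor, and taper the reparametrization to the
identity near $\partial D$.
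\end{proof}

We will measure size after applying a homeomorphism $\Phi$ of $\R^3$. For a set
$X$ and homeomorphisms $g,h$ of $\R^3$, put $|X|_\Phi=\diam\Phi(X)$ and
\[
d_\Phi(g,h)=\sup_{x\in\R^3}\max\bigl\{\,|\Phi g(x)-\Phi h(x)|,\
|\Phi g^{-1}(x)-\Phi h^{-1}(x)|\,\bigr\}.
\]
With $d=d_{\id}$ we have $d_\Phi(g,h)=d(\Phi g\Phi^{-1},\Phi h\Phi^{-1})$.

\begin{lemma}\label{ConjugationLemma}
Let $j$ and $h$ be homeomorphisms of $\R^3$. Suppose that $j$ is the identity off
a union of disjoint sets $O$, each of which it preserves, and that $|O|_\Phi$,
$|h(O)|_\Phi$ and $|h^{-1}(O)|_\Phi$ are always at most $c$. Then
$d_\Phi(jhj^{-1},h)\le 2c$.
\end{lemma}
\begin{proof}
The points $x$ and $j^{-1}(x)$ are equal or lie in one set $O$. So
$\Phi h^{\pm1}j^{-1}(x)$ is within $c$ of $\Phi h^{\pm1}(x)$. Also $\Phi j$ is
everywhere within $c$ of $\Phi$.
\end{proof}

\subsection{Main Result}

\begin{theorem}[\textbf{Main Theorem}]\label{MainTheorem}
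There is an embedding $e\colon B\to\R^3$ with the following two properties.
\begin{enumerate}
\item For every rotation $r\in\SO$ there is a homeomorphism $H_r$ of $\R^3$ such
that $H_r(e(x))=e(r(x))$ for all $x\in B$.
\item The $2$-sphere $\Sigma=e(S)$ is wild, and is not locally tame at any point.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not assert that $r\mapsto H_r$ is continuous or that it is a homomorphism.
In particular the theorem says nothing about extending isotopies of $\Sigma$.
\end{remark}

\begin{corollary}
There is a wild $2$-sphere that is homogeneously embedded in $\R^3$.
\end{corollary}
\begin{proof}
Each $H_r$ preserves $\Sigma$, and $\SO$ is transitive on $S$.
\end{proof}

\section{Forests and General Position}\label{ForestSection}

\subsection{Forests}
Let $A$ and $Z$ be disjoint tangles in $E$ whose union holds $\mu$. Call $t>1$
\emph{admissible} if $\mu$ lies outside $B_t$ and $(A\cup Z)\cap B_t$ consists of
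descending arcs joining $S_t$ to $S$. Every $t>1$ close enough to $1$ is
admissible.

A \emph{forest under} $A$ is a finite graph $Y\subset E-Z$ such that, for some
admissible $t$, we have $Y\cap E_t=A\cap E_t$ and $Y\cap B_t$ consists of disjoint
trees, one hanging from each point of $A\cap S_t$. We require that the edges of
these trees be descending, that each branch point have one edge above it and two
below it, that the branch points lie at distinct radii strictly between $1$ and
$t$, and that the leaves lie on $S$. The points of $A\cap S_t$ are not counted as
vertices of $Y$. Thus each arc $a$ of $A$ determines a component $Y_a$ of $Y$,
and $a\cap E_t$ lies in a single edge, the \emph{top edge} of $Y_a$.

A \emph{selection} is a choice of one of the two lower edges at each branch point.
Given a selection, define the \emph{thread} $\theta(y)$ of an edge $y$ as follows.
If $y$ is a top edge or is not selected, then $\theta(y)=y$. If $y$ is selected
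and $y^+$ is the edge above it, then $\theta(y)=\theta(y^+)\cup y$. The thread
$\theta(p)$ of a leaf $p$ is the thread of the edge that ends at $p$.

Let $Q$ be a thin regular neighborhood of $Y$ in $E$ that misses $Z\cup\mu$. It is
made of a ball for each branch point and a solid cylinder for each edge, and it
meets $S$ in one disk at each leaf. If $Y'$ is a union of edges, then $Q(Y')$
denotes the union of the pieces belonging to these edges and to the branch points
on them.

The next theorem gives a single tangle that can be arranged along the threads of
any one of several selections.

\begin{theorem}\label{ForestTheorem}
Let $\theta_1,\dots,\theta_k$ denote the threads of $k$ selections on $Y$. There
are a tangle $A^*\subset Q$, having one arc $\alpha_p$ for each leaf $p$, and
diffeomorphisms $j_1=\id,j_2,\dots,j_k$ of $\R^3$ supported in $\Int Q$, such that
\begin{enumerate}
\item $A^*\cup Z$ holds $\mu$, and
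\item $j_i(\alpha_p)\subset Q(\theta_i(p))$ for all $i$ and $p$.
\end{enumerate}
Both ends of $\alpha_p$ lie in the disk of $Q\cap S$ at $p$.
\end{theorem}
\begin{proof}
We lower a sphere $S_u$ from $S_t$ to $S$. For each point at which $S_u$ crosses
an edge $y$, we keep an arc in $E_u$ whose two ends lie in the disk of $Q\cap S_u$
at that point. We maintain the following conditions. These arcs, together with
$Z\cap E_u$, form a tangle that holds $\mu$. The maps $j_i$ are supported in
$\Int Q-B_u$. The map $j_i$ takes an arc belonging to $y$ into the interior of
$Q(\theta_i(y))$ relative to $E_u$.

To begin, let $u=t$ and $j_i=\id$, and double each arc of $A\cap E_t$ in a thin
tube. The conditions hold by Lemma \ref{ClaspLemma}(1) and (2).

As $S_u$ moves down an edge, prolong the end disk of the most recent tube to a thin
cylinder that follows the edge, with its cross sections in the spheres $S_u$.
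Prolong the two ends of the arc as product lines in this cylinder. The conditions
are preserved, by Lemma \ref{ClaspLemma}(1).

Suppose that $S_u$ is just above a branch point $v$, with upper edge $y$ and lower
edges $y'$ and $y''$. Let $S_{u'}$ be just below $v$. Prolong the ends of the arc
belonging to $y$ by two descending arcs in the ball of $Q$ at $v$, so that one
ends at $y'\cap S_{u'}$ and the other at $y''\cap S_{u'}$. Prolong all other arcs
as before. Let $T$ be a tube about the prolonged arc, so thin that $j_i(T)$ lies in
the relative interior of $Q(\theta_i(y))$ for every $i$. Short segments at the two
ends of $T$ lie in the ball at $v$ and below $S_u$, where every $j_i$ is the
identity.

Double the arc in $T$. This gives one arc belonging to $y'$ and one belonging to
$y''$, and the new tangle holds $\mu$. By Lemma \ref{ClaspLemma}(3) we may place
the clasp so that the arc of the edge not chosen by the first selection lies in its
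short end segment. For $i\ge2$, the same lemma gives a diffeomorphism $\sigma_i$
supported in $\Int T$ that moves the arc of the edge not chosen by the $i$th
selection into its short end segment. Replace $j_i$ by $j_i\sigma_i$.

The new $j_i$ takes the arc of the unselected edge into the ball at $v$. It takes
the arc of the selected edge into $Q(\theta_i(y))$, and $\theta_i(y)$ is part of the
thread of that edge. Its effect on the other arcs has not changed. So the
conditions hold for $u'$. When $u$ reaches $1$ they give the theorem.
\end{proof}

\subsection{Combs}
A component of a forest is a \emph{comb} if one end of its top edge is a leaf
$p_0$, and its branch points $v_1,\dots,v_L$ lie in descending order on a single
path, the \emph{spine}. The spine ends at a leaf $p_{L+1}$, and an edge called a
\emph{leg} joins each $v_i$ to a leaf $p_i$. On a comb we always select the legs.
Then $\theta(p_0)$ is the top edge, $\theta(p_i)$ consists of the $i$th leg and the
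edge above it for $1\le i\le L$, and $\theta(p_{L+1})$ is the last edge of the
spine.

Apply Theorem \ref{ForestTheorem} with this one selection, and write $\alpha_i$
for the arc at $p_i$. These arcs form a chain. If the last arc $\alpha_{L+1}$ is
ignored, the chain can be unravelled one link at a time.

\begin{theorem}\label{CombTheorem}
For $0\le i\le L$, let $U_i$ be an open neighborhood of the disk of $Q\cap S$ at
$p_i$ that misses $Q(\theta(p_k))$ for all $k<i$. There are arcs
$\beta_i\subset U_i\cap Q(\theta(p_i))$, properly embedded in $E$, and
diffeomorphisms $K_i$ supported in $\Int Q(\theta(p_i))$, such that
\[
K_{l-1}\cdots K_1K_0(\beta_i)=
\begin{cases}\alpha_i&\text{if }i<l,\\ \beta_i&\text{if }i\ge l,\end{cases}
\qquad 0\le l\le L+1.
\]
\end{theorem}
\begin{proof}
The arc $\alpha_i$ was created by the doubling at $v_i$, or by the initial doubling
if $i=0$, and was afterwards only prolonged. Let $T_i$ be the tube used for that
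doubling together with its prolongation down to $p_i$. Then
$T_i\subset Q(\theta(p_i))$, and $T_i$ is a copy of $D\times[0,1]$ with
$D\times\{0\}\subset S$ and $\alpha_i\subset\Int D\times[0,1)$. The tube was chosen
to miss the arcs already present, and the prolongations follow different edges. So
$T_i$ misses $\alpha_k$ for $k<i$.

By Lemma \ref{ClaspLemma}(3) there is a diffeomorphism $K_i$ supported in
$\Int T_i$ such that $\beta_i=K_i^{-1}(\alpha_i)$ lies in $U_i$. Now $K_k$ fixes
$\beta_i$ when $k<i$, and fixes $\alpha_i$ when $k>i$. The formula follows.
\end{proof}

\subsection{Free Sets of Rotations}
Call a finite set $F\subset\SO$ \emph{free} if it is a basis of a free subgroup.
Any finite set can be made free by an arbitrarily small perturbation. Indeed,
$\SO$ contains free groups of every finite rank \cite{Wa85}. So each nontrivial
reduced word in $k$ letters is an analytic map on $\SO^k$ that equals the identity
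only on a nowhere dense set, and Baire's theorem applies.

Let $F$ be free. We identify a reduced word $w$ in $F\cup F^{-1}$ with the rotation
it represents, and write $|w|$ for its length. Given diffeomorphisms $h_f$ for
$f\in F$, we write $h_w$ for the corresponding product of the $h_f^{\pm1}$.

A forest $Y$ is \emph{$M$-generic} if the points $w(p)$, for $p$ a leaf and
$|w|\le M$, are all distinct and do not lie on $Z$. A nontrivial rotation fixes only
two points of $S$, so this can be arranged by an arbitrarily small motion of the
leaves.

\begin{theorem}\label{PositionTheorem}
Let $F$ be free, let $Y$ be $M$-generic, and for $f\in F$ let $h_f$ be a
diffeomorphism of $\R^3$ that agrees with $f$ near $B$. After arbitrarily small
changes of the $h_f$ on a compact subset of $\Int E$, the graphs $h_w(Y)$ with
$|w|\le M$ are pairwise disjoint and miss $Z\cup\mu$.
\end{theorem}
\begin{proof}
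List the words in order of length. Suppose that the graphs for the words before $w$
are pairwise disjoint and miss $Z\cup\mu$, and let $X$ be the union of these graphs
with $Z\cup\mu$. Write $w=xw'$, where $x\in F\cup F^{-1}$ and $|w'|<|w|$. Since $Y$
is $M$-generic, the one-dimensional sets $h_{w'}(Y)$ and $h_x^{-1}(X)$ do not meet
on $S$. By general position there is a small diffeomorphism $\sigma$ that moves the
first off the second. We take $\sigma$ to be supported near $h_{w'}(Y)$, away from
$B$ and from the other earlier graphs. Replace $h_x$ by $h_x\sigma$, and so
$h_{x^{-1}}$ by $\sigma^{-1}h_x^{-1}$.

Now $h_w(Y)$ misses $X$. The earlier graphs are related to one another by the edges
of the Cayley tree that join earlier words. The change affects only the edge from
$w'$ to $xw'$, which is not among them. So the earlier graphs are unchanged.
\end{proof}

\section{Matching a Stage with its Rotations}\label{StageSection}

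\subsection{Setup}
Let $V$ be the open ball of radius $1/4$ about the south pole $(0,0,-1)$.

\begin{definition}
Let $0<\eta\le\eps$. A \emph{stage with constants $(\eps,\eta)$} consists of a
diffeomorphism $\Phi$ of $\R^3$, a finite set $F\subset\SO$, diffeomorphisms $h_f$
of $\R^3$ for $f\in F$, an integer $N\ge2$, and disjoint tangles $A$ and $Z$ in
$E$, such that:
\begin{itemize}
\item[(S1)] There is $R>1$ such that $A\subset\Int B_R$ and each $h_f$ agrees with
$f$ on $B_R$.
\item[(S2)] Every rotation is within $N^{-2}$ of an element of $F$. Every
$X\subset B$ with $\diam X\le10/N$ has $|X|_\Phi<\eps$.
\item[(S3)] $|r(a)|_\Phi<\eta$ for every arc $a$ of $A$ and every product $r$ of at
most $2N$ elements of $F\cup F^{-1}$, including the empty product.
\item[(S4)] $A\cup Z$ holds $\mu$, the map $\Phi$ fixes $\mu$ pointwise, and
$\Phi(Z)\subset V$.
\end{itemize}
\end{definition}

The ball $\Phi(B)$ approximates the final cell, and $\Phi h_f\Phi^{-1}$ approximates
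the extension of $f$. The arcs $\Phi(A)$ are small handles on this ball. Together
with the arcs $\Phi(Z)$, which stay near the south pole, they keep $\mu$ from being
contracted.

\begin{theorem}\label{StageTheorem}
Suppose a stage with constants $(\eps,\eta)$ is given, where $\eta<1/100$ and
$\Phi$ moves each point of $B$ less than $1/10$. Let $n$ be a positive integer.
Then there is $c>0$ such that for every $\eta'\in(0,\eta]$ there is a stage
$(\Phi',F',(h'_f),N',A',Z')$ with constants $(10\eta,\eta')$ and the following
properties.
\begin{enumerate}
\item $N'\ge2N$, and $|\Phi'(x)-\Phi(x)|<3\eta$ for all $x\in B$.
\item Each $f\in F'$ has a \emph{parent} $\bar f\in F$, within $N^{-2}$ of $f$,
such that
\[
d\bigl(\Phi'h'_f\Phi'^{-1},\ \Phi h_{\bar f}\Phi^{-1}\bigr)<20\eps .
\]
\item The distance from $\Phi'(B)$ to $\mu$ is at least $c$, and
$|\Phi'(x)-\Phi'(y)|\ge c$ whenever $x,y\in B$ and $|x-y|\ge1/n$.
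\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. Choose $N'\ge2N$ so that
\begin{equation}\label{NewN}
|X|_\Phi<\eta\quad\text{whenever } X\subset B\text{ and }\diam X\le10/N'.
\end{equation}
Choose a free set $F'$ such that every rotation is within $N'^{-2}$ of one of its
elements. For each $f\in F'$ choose $\bar f\in F$ within $N^{-2}$ of $f$. From now
on, $w$ denotes a reduced word in $F'\cup F'^{-1}$.

Two lemmas do most of the work. The first replaces the old rotations by the new
ones. It makes an error of order $\eps$ in the maps, but keeps the arcs of size of
order $\eta$. The second increases the range of words under which the arcs stay
small from $N$ to $2N'+1$.

\begin{lemma}\label{TwistLemma}
There are diffeomorphisms $g_f$ for $f\in F'$, each agreeing with $f$ near $B$, and
a tangle $A_1$ disjoint from $Z$, such that
\begin{enumerate}
\item $d_\Phi(g_f,h_{\bar f})<7\eps$,
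\item $A_1\cup Z$ holds $\mu$, and
\item $|g_w(a)|_\Phi<2\eta$ for every arc $a$ of $A_1$ and every $|w|\le N$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{ChainLemma}
There are diffeomorphisms $h'_f$ for $f\in F'$, disjoint tangles $A'$ and $Z'$, and
a diffeomorphism $\psi$ that is the identity on $B\cup\mu$, such that
\begin{enumerate}
\item each $h'_f$ agrees with $f$ on a ball $B_{R'}$, where $R'>1$ and
$A'\subset\Int B_{R'}$,
\item $d_\Phi(\psi h'_f\psi^{-1},g_f)<4\eps$,
\item $A'\cup Z'$ holds $\mu$, and $\Phi\psi(Z')\subset V$, and
\item the arcs $w(\beta)$, for $\beta$ an arc of $A'$ and $|w|\le2N'+1$, are
pairwise disjoint, miss $Z'\cup\mu$, have diameter less than $1/(4n)$, and satisfy
$|w(\beta)|_{\Phi\psi}<3\eta$.
\end{enumerate}
\end{lemma}

All the size estimates below are strict inequalities for finitely many compact
sets. They therefore survive small perturbations of the sets and maps, and passage
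to thin neighborhoods. We use this without further comment.

\subsection{Proof of Lemma \ref{TwistLemma}}

\subsubsection{Twisting the maps}
Choose an admissible $t<\min(R,1+1/N)$ so close to $1$ that
\begin{equation}\label{Coarse}
|X|_\Phi<\eps\quad\text{whenever } X\subset B_t\text{ and }\diam X\le10/N,
\end{equation}
and so that $|I|_\Phi<\eta/2$ for every radial segment $I$ from $S_t$ to $S$. This
is possible by (S2) and compactness.

Write $f=\exp(\xi_f)\bar f$, where $\xi_f$ is an infinitesimal rotation of norm at
most $N^{-2}$. Let $\lambda\colon[0,\infty)\to[0,1]$ be smooth and nonincreasing,
equal to $1$ near $[0,1]$ and to $0$ near $[t,\infty)$. Define
\[
g_f=\tau_fh_{\bar f},\qquad\text{where}\quad
\tau_f(x)=\exp\bigl(\lambda(|x|)\xi_f\bigr)x .
\]
Then $g_f=f$ near $B$ and $g_f=h_{\bar f}$ on $E_t$. By \eqref{Coarse},
$d_\Phi(g_f,h_{\bar f})<\eps$.

For $u\le R$, the map $g_w$ acts on $S_u$ as a rotation. As $u$ varies, this
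rotation moves with speed at most $|w|N^{-2}|\lambda'(u)|$. For $t\le u\le R$ it is a
fixed product of $|w|$ elements of $F\cup F^{-1}$. So (S3) gives
\begin{equation}\label{Top}
|g_w(a\cap E_t)|_\Phi<\eta\qquad\text{for all arcs $a$ of $A$ and all }|w|\le N+1.
\end{equation}

\subsubsection{Building the forest}
A \emph{$w$-ray} is the preimage under $g_w$ of a radial segment from $S_t$ to $S$.
Exactly one $w$-ray passes through each point of the shell between these spheres.
Choose radii $t=t_0>t_1>\dots>t_l=1$. From each point of $A\cap S_t$ draw one edge
for each word $w$ with $|w|\le N$, following the $w$-ray down to $S_{t_1}$. From the
lower end of each of these edges do the same down to $S_{t_2}$, and continue until
$S$ is reached. We regard the result as a map of a disjoint union of abstract trees
into the shell. It need not be an embedding. Take the radii so close together that
$|g_w(y)|_\Phi<\eta/2$ for every edge $y$ and every $|w|\le N$.

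Along a descending path in one of these trees, the direction $x/|x|$ moves with
speed at most $N^{-1}|\lambda'(u)|$. After $g_w$ is applied, with $|w|\le N+1$, it
moves with speed at most $(2N+1)N^{-2}|\lambda'(u)|$, and so through a total angle
of at most $3/N$. The image of each tree under $g_w$ therefore has diameter less
than $8/N$. Writing $Y_a$ for the union of $a\cap E_t$ with its two trees, we get
from \eqref{Coarse} and \eqref{Top} that
\begin{equation}\label{TreeSize}
|g_w(Y_a)|_\Phi<\eta+2\eps\le3\eps\qquad\text{for }|w|\le N+1 .
\end{equation}

Fix $w$ with $|w|\le N$. Consider a path that begins with an arc $a\cap E_t$, or with
any one edge, and afterwards uses only edges drawn for the word $w$. The map $g_w$
takes everything after the first piece into one radial segment. So the image of
the path under $\Phi g_w$ has diameter less than $2\eta$.

Now spread each vertex out into a very small descending binary tree, and put the
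result in general position. This gives an $N$-generic forest $Y$ under $A$ that
still satisfies \eqref{TreeSize}. For each $|w|\le N$ define a selection as follows.
In each of the small binary trees, select the edges of the path that leads to the
outgoing edge drawn for $w$, and choose arbitrarily at the other branch points. Each
thread $\theta_w(p)$ of this selection is close to part of a path of the kind just
considered. Hence
\begin{equation}\label{ThreadSize}
|g_w(\theta_w(p))|_\Phi<2\eta\qquad\text{for all leaves $p$ and all }|w|\le N .
\end{equation}

\subsubsection{Sliding the clasps}
By Theorem \ref{PositionTheorem}, perturb the $g_f$ so that the graphs $g_w(Y)$ with
$|w|\le N$ are pairwise disjoint. We keep $d_\Phi(g_f,h_{\bar f})<\eps$,
\eqref{TreeSize} and \eqref{ThreadSize}. Choose $Q$ so thin that the sets $g_w(Q)$
with $|w|\le N$ are pairwise disjoint, and so that \eqref{TreeSize} and
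\eqref{ThreadSize} hold for $Q(Y_a)$ and $Q(\theta_w(p))$.

Apply Theorem \ref{ForestTheorem} to these selections, with the selection for the
empty word first. Let $A_1$ be the resulting tangle and $j_w$ the resulting
diffeomorphisms. Then (2) holds. Define $j$ to be $g_wj_wg_w^{-1}$ on $g_w(Q)$ for
each $|w|\le N$, and the identity elsewhere. It is the identity on $Q$ and near $B$.

The map $j$ preserves each set $g_w(Q(Y_a))$. By \eqref{TreeSize}, Lemma
\ref{ConjugationLemma} applies to these sets and gives
$d_\Phi(jg_fj^{-1},g_f)\le6\eps$. For each arc $\alpha_p$ of $A_1$ and each
$|w|\le N$,
\[
jg_wj^{-1}(\alpha_p)=jg_w(\alpha_p)=g_wj_w(\alpha_p)\subset
g_w\bigl(Q(\theta_w(p))\bigr).
\]
So replacing each $g_f$ by $jg_fj^{-1}$ gives (1) and (3). \qed

\subsection{Proof of Lemma \ref{ChainLemma}}

\subsubsection{Building the combs}
Choose a new number $t<1+1/N$, admissible for $A_1\cup Z$, such that \eqref{Coarse}
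holds and each $g_f$ agrees with $f$ on $B_t$. We build a comb under each arc $a$ of
$A_1$. At one end of $a\cap E_t$, continue along $a$ down to $S$. From the other end,
draw a descending spine to the south pole whose radial projection to $S$ runs along a
shortest great circle arc. Divide the spine into $Nm$ pieces whose projections have
equal length, and drop a radial leg to $S$ from each of the $L=Nm-1$ division points.

Take $t$ so close to $1$, and $m$ so large, that every rotated copy of a leg or of a
piece of a spine has $\Phi$-image of diameter less than $\eta/2$. A small
perturbation turns the combs into a $(2N'+1)$-generic forest $Y$ under $A_1$. Lemma
\ref{TwistLemma}(3) gives
\begin{equation}\label{LinkSize}
|g_w(\theta(p))|_\Phi<3\eta\qquad\text{for all leaves $p$ and all }|w|\le N .
\end{equation}
In each comb, group the threads into $N$ blocks
\[
P_k=\bigcup_{km\le i<(k+1)m}\theta(p_i),\qquad 0\le k<N .
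\]
A block consists of at most $m$ consecutive pieces of the spine with their legs,
together with part of $a$ when $k=0$. The pieces of the spine and the legs form a
subset of $B_t$ of diameter less than $10/N$, on which $g_w$ is a rotation. Therefore
\begin{equation}\label{BlockSize}
|g_w(P_k)|_\Phi<\eps+2\eta\le3\eps\qquad\text{for }|w|\le N .
\end{equation}
Since $\Phi$ moves the south pole less than $1/10$ and $\eta<1/100$, we also have
\begin{equation}\label{LastEdge}
\Phi(\theta(p_{L+1}))\subset V .
\end{equation}

By Theorem \ref{PositionTheorem}, perturb $g_f$ to $h'_f$ so that the graphs $h'_w(Y)$
with $|w|\le N$ are pairwise disjoint and miss $Z\cup\mu$. We arrange that
$d_\Phi(h'_f,g_f)<\eps$, and that \eqref{LinkSize} and \eqref{BlockSize} hold with
$h'_w$ in place of $g_w$. Choose $R'>1$ so that each $h'_f$ agrees with $f$ on
$B_{R'}$.

Since $Y$ is $(2N'+1)$-generic, we can choose a small open round ball $U_p$ about
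each leaf $p$ so that the following hold.
\begin{itemize}
\item The balls $w(U_p)$ with $|w|\le2N'+1$ have disjoint closures, lie in
$\Int B_{R'}$, miss $Z\cup\mu$, have diameter less than $1/(4n)$, and satisfy
$|w(U_p)|_\Phi<\eta$.
\item If $N<|w|\le2N'+1$, then the closure of $w(U_p)$ misses $h'_{w'}(Y)$ for every
$|w'|\le N$.
\item In each comb, the closure of $U_{p_i}$ misses $\theta(p_k)$ for $k<i$.
\end{itemize}
Then choose $Q$ so thin that its disk at each leaf $p$ lies in $U_p$, and so that
all these disjointness statements, together with \eqref{LinkSize}--\eqref{LastEdge},
hold for the corresponding parts of $Q$.

\subsubsection{Tapering the chains}
Apply Theorems \ref{ForestTheorem} and \ref{CombTheorem} to $Y$. They give a tangle
$A^*$ such that $A^*\cup Z$ holds $\mu$. In each comb they give arcs $\alpha_i$, arcs
$\beta_i\subset U_{p_i}$, and diffeomorphisms $K_i$. Different combs have disjoint
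neighborhoods, so we may let $K_i$ act on all of them at once. Put
\[
\kappa_k=K_{km-1}\cdots K_1K_0\qquad(0\le k\le N),
\]
so that $\kappa_0=\id$. These maps have three properties.
\begin{itemize}
\item $\kappa_k(\beta_i)$ is $\alpha_i$ or $\beta_i$, and so lies in
$Q(\theta(p_i))$.
\item $\kappa_N(\beta_i)=\alpha_i$ for $0\le i\le L$.
\item $\kappa_{k+1}\kappa_k^{-1}$ is supported in the disjoint sets $Q(P_k)$, one for
each comb, and preserves each of them.
\end{itemize}

Let $\ell(w)=\max(N-|w|,0)$. Define
\[
\psi=h'_w\,\kappa_{\ell(w)}\,(h'_w)^{-1}\quad\text{on }h'_w(Q),\ |w|\le N,
\]
and let $\psi$ be the identity elsewhere. Thus $\psi$ forms the whole of each chain
in $Q$, and one block less each time $|w|$ increases by one. It is the identity on
$B\cup Z\cup\mu$.

Let $x\in F'\cup F'^{-1}$. Since $\ell(w)=0$ for $|w|\ge N$, the map
$h'_x\psi(h'_x)^{-1}$ is also supported in the sets $h'_w(Q)$ with $|w|\le N$. On
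$h'_w(Q)$ it equals $h'_w\kappa_{\ell(x^{-1}w)}(h'_w)^{-1}$. Hence
$\psi h'_x\psi^{-1}=\omega h'_x$, where $\omega$ is the identity off these sets and
\[
\omega=h'_w\,\kappa_{\ell(w)}\kappa_{\ell(x^{-1}w)}^{-1}\,(h'_w)^{-1}
\quad\text{on }h'_w(Q).
\]
The numbers $\ell(w)$ and $\ell(x^{-1}w)$ differ by at most one. So $\omega$ moves a
point only within a set $h'_w(Q(P_k))$, and by \eqref{BlockSize} the map $\Phi\omega$
is everywhere within $3\eps$ of $\Phi$. Taking $x=f$ and $x=f^{-1}$ gives
$d_\Phi(\psi h'_f\psi^{-1},h'_f)\le3\eps$. This proves (2).

\subsubsection{The new tangles}
Let $A'$ be the union, over all combs, of the arcs $\beta_0,\dots,\beta_L$. Then (1)
holds. Let $Z^*$ be the union of $Z$ with the last arcs $\alpha_{L+1}$ of all combs,
and put $Z'=\psi^{-1}(Z^*)$. The map $\psi$ preserves $E$, fixes $\mu$, and takes
$A'\cup Z'$ to $A^*\cup Z$. So $A'\cup Z'$ holds $\mu$. Also
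$\Phi\psi(Z')=\Phi(Z^*)\subset V$, by (S4) and \eqref{LastEdge}. This proves (3).

The arcs $w(\beta_i)$ lie in the balls $w(U_{p_i})$, so they are pairwise disjoint,
miss $\mu$, and have diameter less than $1/(4n)$. If $|w|\le N$, then
$w(\beta_i)=h'_w(\beta_i)$ and
\[
\psi(w(\beta_i))=h'_w\kappa_{\ell(w)}(\beta_i)\subset
h'_w\bigl(Q(\theta(p_i))\bigr).
\]
By \eqref{LinkSize}, $|w(\beta_i)|_{\Phi\psi}<3\eta$. The arc $\psi(w(\beta_i))$ misses
$Z^*$, because it equals $\alpha_i$ if $w$ is empty, and otherwise lies in $h'_w(Q)$,
which misses $Q\cup Z$. If $N<|w|\le2N'+1$, then $w(U_{p_i})$ is fixed pointwise by
$\psi$, misses $Q\cup Z$, and satisfies $|w(U_{p_i})|_\Phi<\eta$. This proves (4).
\qed

\subsection{Proof of Theorem \ref{StageTheorem}}
It remains to shrink the arcs. Consider the arcs $w(\beta)$, where $\beta$ is an arc
of $A'$ and $|w|\le2N'$. Their images under the maps $(h'_f)^{\pm1}$ are arcs of the
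same form with words of length at most $2N'+1$. By Lemma \ref{ChainLemma}(4), they
have disjoint compact neighborhoods $O$ in $\R^3$ that miss $Z'\cup\mu$, have
diameter less than $1/(4n)$, and satisfy
\[
|O|_{\Phi\psi}<3\eta,\qquad |(h'_f)^{\pm1}(O)|_{\Phi\psi}<3\eta\quad(f\in F').
\]
Let $G$ be the union of $B$ with these neighborhoods. It is compact and misses $\mu$,
and $\Phi\psi$ fixes $\mu$. Choose $c>0$ so that $\Phi\psi(G)$ is at distance at least
$c$ from $\mu$, and so that $|\Phi\psi(x)-\Phi\psi(y)|\ge c$ whenever $x,y\in G$ and
$|x-y|\ge1/(2n)$.

Now let $\eta'$ be given. A smooth arc can be shrunk toward one of its points by a
diffeomorphism supported in any neighborhood of the arc. So there is a
diffeomorphism $\chi$, supported in the interiors of the sets $O$ and preserving each
of them, such that $|\chi(w(\beta))|_{\Phi\psi}<\eta'$ for all the arcs under
consideration. Put
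\[
\Phi'=\Phi\psi\chi .
\]

Since $\psi$ is the identity on $B$, we have $|\Phi'(x)-\Phi(x)|<3\eta$ for $x\in B$.
This is (1). Lemma \ref{ConjugationLemma} gives
$d_{\Phi\psi}(\chi h'_f\chi^{-1},h'_f)\le6\eta$. Together with Lemmas
\ref{TwistLemma}(1) and \ref{ChainLemma}(2), this bounds the distance in (2) by
$7\eps+4\eps+6\eta<20\eps$. The map $\chi$ takes $B$ into $G$ and moves points less than
$1/(4n)$, so (3) follows from the choice of $c$.

Finally we check that the new data form a stage. Condition (S1) is Lemma
\ref{ChainLemma}(1). Condition (S2), with constant $10\eta$, follows from the choice of
$F'$, from \eqref{NewN} and from (1). Condition (S3) holds by the choice of $\chi$.
Condition (S4) follows from Lemma \ref{ChainLemma}(3), since $\chi$ is the identity on
$Z'\cup\mu$. \qed

\section{Proof of the Main Result}\label{MainSection}

Let $\eps_0=\eta_0=1/1000$. Let $A_0$ be a single unknotted arc in $E$, of diameter less
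than $\eta_0$, with its ends on $S$ near the north pole $(0,0,1)$. Let $\mu$ be a small
meridian of $A_0$. It bounds a disk $\Delta$ that lies within $1/100$ of the north pole.
The group $\pi_1(E-A_0)$ is infinite cyclic and is generated by $\mu$, so $A_0$ holds
$\mu$. Put $Z_0=\emptyset$ and $\Phi_0=\id$. Choose $N_0$ with $10/N_0<\eps_0$, choose a
finite set $F_0$ that comes within $N_0^{-2}$ of every rotation, and let $h^0_f=f$ for
$f\in F_0$. These data form a stage with constants $(\eps_0,\eta_0)$.

Given the $n$th stage, apply Theorem \ref{StageTheorem} with the integer $n+1$ to obtain
a number $c_n$. Choose
\[
0<\eta_{n+1}<\min(\eta_n,c_n)/20 ,
\]
and let $(\Phi_{n+1},F_{n+1},(h^{n+1}_f),N_{n+1},A_{n+1},Z_{n+1})$ be the resulting stage.
Its constants are $\eps_{n+1}=10\eta_n$ and $\eta_{n+1}$. Since $\sum3\eta_n<1/10$, the
hypotheses of the theorem hold at every step.

\begin{lemma}\label{EmbeddingLemma}
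The maps $\Phi_n|B$ converge uniformly to an embedding $e\colon B\to\R^3$. It moves
each point less than $1/10$, and $e(B)$ misses $\mu$.
\end{lemma}
\begin{proof}
Theorem \ref{StageTheorem}(1) gives the convergence and the bound $1/10$. It also shows
that on $B$ the map $e$ is within
\[
3(\eta_{n+1}+\eta_{n+2}+\cdots)<4\eta_{n+1}<c_n/5
\]
of $\Phi_{n+1}$. By Theorem \ref{StageTheorem}(3), $e(B)$ misses $\mu$, and
$e(x)\ne e(y)$ whenever $|x-y|\ge1/(n+1)$. Since $n$ is arbitrary, $e$ is one-to-one.
\end{proof}

\begin{lemma}\label{ExtensionLemma}
For every $r\in\SO$ there is a homeomorphism $H_r$ of $\R^3$ with $H_re=er$ on $B$.
\end{lemma}
\begin{proof}
Put $\delta_n=\sum_{i\ge n}N_i^{-2}$, which tends to $0$. The set of elements of $F_n$
within $\delta_n$ of $r$ is finite and nonempty. The parent of an element of the
$(n+1)$st such set lies in the $n$th. By K\"onig's lemma there is a sequence
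$f_n\in F_n$, converging to $r$, in which $f_n$ is the parent of $f_{n+1}$.

Let $H_n=\Phi_nh^n_{f_n}\Phi_n^{-1}$. Then $d(H_{n+1},H_n)<20\eps_n$, and
$\sum\eps_n<\infty$. So the maps $H_n$ and their inverses converge uniformly on $\R^3$.
The two limits are continuous and inverse to each other, and hence $H_r=\lim H_n$ is a
homeomorphism. For $x\in B$,
\[
H_r(e(x))=\lim H_n(\Phi_n(x))=\lim\Phi_n(f_n(x))=e(r(x)).\qedhere
\]
\end{proof}

\begin{lemma}\label{EssentialLemma}
The curve $\mu$ is not null-homotopic in $\R^3-(e(B)\cup V)$.
\end{lemma}
\begin{proof}
Suppose that $\mu$ bounds a singular disk in this set. The image of the disk is at a
positive distance from $e(B)$. Each arc of $\Phi_n(A_n)$ meets $\Phi_n(B)$ and, by (S3),
has diameter less than $\eta_n$. So for large $n$ the disk misses $\Phi_n(B\cup A_n)$. It
also misses $\Phi_n(Z_n)$, which lies in $V$. Since $\Phi_n$ fixes $\mu$, applying
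$\Phi_n^{-1}$ contracts $\mu$ in $E-(A_n\cup Z_n)$. This contradicts (S4).
\end{proof}

\noindent\textbf{Proof of Theorem \ref{MainTheorem}.}
Part (1) is Lemma \ref{ExtensionLemma}. For part (2), suppose that $\Sigma=e(S)$ is tame,
and let $g$ be a homeomorphism of $\R^3$ with $g(\Sigma)=S$. The set $e(B)$ is the closure
of the bounded component of $\R^3-\Sigma$. So $ge$ is a homeomorphism of $B$, and it
extends radially to $\R^3$. It follows that $e$ extends to a homeomorphism $\bar e$ of
$\R^3$.

Since $e$ moves points less than $1/10$, the disk $\bar e^{-1}(\Delta)$ meets $B$ only
where $x_3>1/2$. For the same reason, the compact set $\bar e^{-1}(\overline V\cup\mu)$
meets $B$ only where $x_3<0$. So the upper half of $B$ has a neighborhood $W$ that misses
this compact set. Pushing down along vertical lines gives a homeomorphism $k$ of $\R^3$,
supported in $W$, with $k(B)\subset B\cap\{x_3\le1/2\}$. Then
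$\bar ek^{-1}\bar e^{-1}(\Delta)$ is a disk that is bounded by $\mu$ and misses both $e(B)$
and $V$. This contradicts Lemma \ref{EssentialLemma}. Hence $\Sigma$ is wild.

If $\Sigma$ were locally tame at one point, then by part (1) it would be locally tame at
every point. A locally tame $2$-sphere in $\R^3$ is tame \cite{Bi54}. So $\Sigma$ is not
locally tame at any point. \qed

\section{Questions}\label{QuestionSection}

\begin{enumerate}
\item The estimate \eqref{BlockSize} uses the fact that long words in the generators
still act on $S$ by isometries. Does a closed surface of genus at least two have a
homogeneous wild embedding in $\R^3$?
\item Which groups of homeomorphisms of $S$ can take the place of $\SO$ in Theorem
\ref{MainTheorem}? Can the M\"obius group?
\item Is there a wild $2$-sphere in $\R^3$ that is homogeneously embedded by means of
bi-Lipschitz homeomorphisms? See \cite{GRZ05} for the case of Cantor sets.
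\end{enumerate}

\begin{thebibliography}{GRW\v{Z}11}

\bibitem[Ale24]{Al24}
J.~W. Alexander, \emph{An example of a simply connected surface bounding a region which
is not simply connected}, Proc. Nat. Acad. Sci. U.S.A. \textbf{10} (1924), 8--10.

\bibitem[AK70]{AK70}
D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic
diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem[Ber75]{Be75}
I.~D. Berg, \emph{On approximation of normal operators by weighted shifts}, Michigan
Math. J. \textbf{21} (1975), 377--383.

\bibitem[Bin52]{Bi52}
R.~H. Bing, \emph{A homeomorphism between the $3$-sphere and the sum of two solid horned
spheres}, Ann. of Math. (2) \textbf{56} (1952), 354--362.

\bibitem[Bin54]{Bi54}
R.~H. Bing, \emph{Locally tame sets are tame}, Ann. of Math. (2) \textbf{59} (1954),
145--158.

\bibitem[Bin61a]{Bi61a}
R.~H. Bing, \emph{A wild surface each of whose arcs is tame}, Duke Math. J. \textbf{28}
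(1961), 1--15.

\bibitem[Bin61b]{Bi61b}
R.~H. Bing, \emph{A surface is tame if its complement is $1$-ULC}, Trans. Amer. Math.
Soc. \textbf{101} (1961), 294--305.

\bibitem[Bot67]{Bo67}
H.~G. Bothe, \emph{Ein homogen wilder Knoten}, Fund. Math. \textbf{60} (1967), 271--283.

\bibitem[Bur75]{Bu75}
C.~E. Burgess, \emph{Embeddings of surfaces in Euclidean three-space}, Bull. Amer. Math.
Soc. \textbf{81} (1975), 795--818.

\bibitem[Bur77]{Bu77}
C.~E. Burgess, \emph{Spheres in $E^3$ which are homogeneous over a $0$-dimensional set},
Proc. Amer. Math. Soc. \textbf{63} (1977), 171--174.

\bibitem[BC71]{BC71}
C.~E. Burgess and J.~W. Cannon, \emph{Embeddings of surfaces in $E^3$}, Rocky Mountain J.
Math. \textbf{1} (1971), 259--344.

\bibitem[Dav78]{Da78}
R.~J. Daverman, \emph{Embeddings of $(n-1)$-spheres in Euclidean $n$-space}, Bull. Amer.
Math. Soc. \textbf{84} (1978), 377--405.

\bibitem[Dav79]{Da79}
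R.~J. Daverman, \emph{Embedding phenomena based upon decomposition theory: wild Cantor
sets satisfying strong homogeneity properties}, Proc. Amer. Math. Soc. \textbf{75} (1979),
177--182.

\bibitem[FA48]{FA48}
R.~H. Fox and E.~Artin, \emph{Some wild cells and spheres in three-dimensional space},
Ann. of Math. (2) \textbf{49} (1948), 979--990.

\bibitem[GRW\v{Z}11]{GRWZ11}
D.~Garity, D.~Repov\v{s}, D.~Wright, and M.~\v{Z}eljko, \emph{Distinguishing
Bing-Whitehead Cantor sets}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1007--1022.

\bibitem[GR\v{Z}05]{GRZ05}
D.~Garity, D.~Repov\v{s}, and M.~\v{Z}eljko, \emph{Uncountably many inequivalent Lipschitz
homogeneous Cantor sets in $\R^3$}, Pacific J. Math. \textbf{222} (2005), 287--299.

\bibitem[Gar79]{Ga79}
G.~G. Garza, \emph{Homogeneity by isotopy}, Proc. Amer. Math. Soc. \textbf{74} (1979),
379--380.

\bibitem[Gil64]{Gi64}
D.~S. Gillman, \emph{Note concerning a wild sphere of Bing}, Duke Math. J. \textbf{31}
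(1964), 247--254.

\bibitem[Hat02]{Ha02}
A.~Hatcher, \emph{Algebraic topology}, Cambridge University Press, Cambridge, 2002.

\bibitem[HV06]{HV06}
G.~Hinojosa and A.~Verjovsky, \emph{Homogeneity of dynamically defined wild knots}, Rev.
Mat. Complut. \textbf{19} (2006), 101--111.

\bibitem[Shi74]{Sh74}
A.~C. Shilepsky, \emph{Homogeneity and extension properties of embeddings of $S^1$ in
$E^3$}, Trans. Amer. Math. Soc. \textbf{195} (1974), 265--276.

\bibitem[Wag85]{Wa85}
S.~Wagon, \emph{The Banach-Tarski paradox}, Cambridge University Press, Cambridge, 1985.

\end{thebibliography}

\end{document}
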